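\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title{The Seshadri Constant of a Very General Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the Jacobian of a very general curve of genus $g$ has
  Seshadri constant $\sqrt g+O(g^{2/5})$. Thus Lazarsfeld's upper
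  bound $\sqrt g$ (see \cite{lazperiods}) is asymptotically sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{lazperiods}, Lazarsfeld showed that Jacobians have much less
local positivity than very general abelian varieties. Let $C$ be a
smooth projective complex curve of genus $g\geq 2$, with Jacobian $J$
and theta divisor $\Theta$. The Seshadri constant of $J$ is
$$\eps(J)=\inf_{\Gamma}\frac{\Theta\cdot\Gamma}{\mult_0\Gamma},$$
where $\Gamma$ runs over the irreducible curves in $J$ through the
origin.
\begin{theo}[Lazarsfeld]\label{upper}
  For every such curve, $\eps(J)\leq\sqrt g$.
\end{theo}
\noindent By contrast, he showed that the Seshadri constant of a very
general principally polarized abelian variety grows linearly with the
dimension.

This leaves the question of how large $\eps(J)$ is when $C$ is very
general. It equals $4/3$ in genus $2$ by Steffens \cite{steffens},
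$12/7$ in genus $3$ by Bauer and Szemberg \cite{bauerszemberg}, and $2$
in genus $4$ by Debarre \cite{debarre}. For large $g$, the best lower
bound of which we are aware has order $\log g$. It comes from
Lazarsfeld's comparison of $\eps(J)$ with the squared length of the
shortest period, together with the work of Buser and Sarnak
\cite{busersarnak}. Periods cannot give more, because Buser and Sarnak
also show that every Jacobian has a nonzero period of squared length
$O(\log g)$.

We determine the asymptotic behavior: for a very general curve of
genus $g$,
$$\eps(J)=\sqrt g+O(g^{2/5}).$$
By semicontinuity it is enough to prove the lower bound for one curve
of each large genus. We prove it for every curve on
$\PP^1\times\PP^1$ that has few nodes and nearly equal degrees over the
two factors (Theorem \ref{main}). Such a curve carries line bundles of
degree about $g$ with about $g/4$ sections. We use the resulting
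singularities of $\Theta$ to force any $\Gamma$ of small ratio into the
locus of differences of two effective divisors of degree less than
about $\sqrt g$. On that locus the ratio can be estimated directly.

\section{Curves on a quadric}

We work over the complex numbers. All implied constants are absolute.
For divisors $A$ and $B$ on a smooth variety, $A\wedge B$ and $A\vee B$
denote their coefficientwise minimum and maximum.

Let $S=\PP^1\times\PP^1$ and $V(k,l)=H^0(S,\OO(k,l))$. We identify
divisor classes on $S$ with pairs of integers, so that
$(\alpha,\beta)\cdot(k,l)=\alpha l+\beta k$. A \emph{ruling} is a fiber
of one of the two projections. An effective divisor of class $(n,0)$ or
$(0,n)$ is a sum of $n$ rulings. If $A$ is effective of class
$(\alpha,\beta)$ we put $|A|=\alpha+\beta$. In general we write
$A=A^+-A^-$, with $A^\pm$ effective and without common components, and
put $|A|=|A^+|+|A^-|$. For effective $A$ and $B$ we have $A\cdot
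B\leq|A||B|$ and $A^2\leq|A|^2/2$.

\begin{defi}
  A smooth curve $C$ is \emph{balanced of width $a$} if it is the
  normalization of an irreducible curve $C_0\subset S$ of class $(a,b)$
  whose singularities are $\nu$ ordinary nodes, where
  $$a\leq b\leq a+a^{4/5}\qquad\mbox{and}\qquad 0\leq\nu\leq a^{4/5}.$$
\end{defi}

\noindent The genus of such a curve is $g=(a-1)(b-1)-\nu$, so $\sqrt
g=a+O(a^{4/5})$.

\begin{lemm}\label{existence}
  There is a balanced curve of every sufficiently large genus $g$.
\end{lemm}
\begin{proof}
  Put $n=\lceil\sqrt g\rceil$, $r=\lfloor\sqrt{n^2-g}\rfloor$ and
  $\nu=n^2-r^2-g$. Then $r<\sqrt{2n}$ and $0\leq\nu\leq2r$. Let
  $a=n-r+1$ and $b=n+r+1$. We have $(a-1)(b-1)-\nu=g$, and for large
  $g$ also $2r\leq a^{4/5}$ and $2\nu\leq a$.

  Blow up $\nu$ distinct points of $S$, with exceptional curves $E_i$.
  Each class $(1,1)-E_i$ is base point free, and therefore so is
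  $(a,b)-2\sum E_i$. This class has positive self-intersection. By
  Bertini's theorem its general member is smooth and irreducible and
  meets each $E_i$ transversally in two points. Its image in $S$ is the
  required $C_0$.
\end{proof}

From now on $C$ is balanced of width $a$, and $a$ exceeds a suitable
absolute constant. Let $\pi:C\longrightarrow S$ be the natural map and
let $\OO_C(k,l)=\pi^*\OO(k,l)$. The divisors $A$ on $S$ that we use
will all satisfy $|A|<a$. They therefore do not involve $C_0$, and
$\pi^*A$ is defined.

We need three elementary facts. First, for $0\leq k<a$ and $0\leq l<b$
the sheaf $\OO(k-a,l-b)$ has neither $H^0$ nor $H^1$, so
$V(k,l)=H^0(C_0,\OO(k,l))$. As $\OO_{C_0}$ has colength $\nu$ in
$\pi_*\OO_C$, we get
\begin{equation}\label{sections}
  (k+1)(l+1)\leq h^0(\OO_C(k,l))\leq(k+1)(l+1)+\nu .
\end{equation}
Second, $K_C\cong\OO_C(a-2,b-2)(-\mathfrak c)$, where $\mathfrak c$ is
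the sum of the points above the nodes. Third, if $A$ and $B$ are
effective and have no common component, then
\begin{equation}\label{overlap}
  \deg(\pi^*A\wedge\pi^*B)\leq2A\cdot B .
\end{equation}
Indeed, $\pi$ is unramified, so the contribution of $q\in C$ to the
left side is at most the intersection multiplicity of $A$ and $B$ at
$\pi(q)$, and the fibers of $\pi$ have at most two points.

For an effective divisor $Z$ on $C$, let $\df(Z;k,l)$ be the dimension
of the cokernel of
$$V(k,l)\longrightarrow H^0(Z,\OO_C(k,l)|_Z).$$
The next lemma says that this defect is small unless much of $Z$ lies
on a curve of low degree. Its proof follows Reider's method
\cite{reider}, in the form used by Beltrametti and Sommese
\cite{beltramettisommese}. It rests on Bogomolov's theorem
\cite{bogomolov} (see also Theorem 7.3.3 of \cite{huybrechtslehn}): if
$\EE$ is a rank two vector bundle on a smooth projective surface with
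$c_1(\EE)=D$ and $D^2>4c_2(\EE)$, then there is an exact sequence
\begin{equation}\label{bog}
  0\longrightarrow\OO(N)\longrightarrow\EE\longrightarrow
  \II_W(D-N)\longrightarrow0
\end{equation}
in which $W$ is a finite subscheme and $2N-D$ has positive square and
positive intersection with every ample class.

\begin{lemm}\label{defect}
  Let $1\leq w<a$ and $\lambda\geq0$ be real numbers, let $k,l\geq w$
  be integers, and let $Z$ be an effective divisor on $C$ of degree
  $z\leq w^2/2$. Suppose that
  $$\deg(Z\wedge\pi^*A)\leq A\cdot(k,l)+\lambda|A|$$
  for every effective $A$ with $|A|\leq2z/w$. Then
  $$\df(Z;k,l)\leq\nu+2(\lambda+1+z/w)\,z/w .$$
\end{lemm}
\begin{proof}
  Let $Z_0\subset S$ be the scheme-theoretic image of $Z$ and let $z_0$
  be its length. The ring $R$ of functions on $Z_0$ is a subring of
  $H^0(\OO_Z)$ of codimension at most $\nu$, so $z-\nu\leq z_0\leq z$.
  Let $\rho(i,j)$ be the number of conditions that $Z_0$ imposes on
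  $V(i,j)$. Then $\df(Z;k,l)=z-\rho(k,l)$.

  Put $\mu=\lceil\lambda+z/w\rceil$. We claim that
  $\rho(k+\mu,l+\mu)=z_0$. Suppose not, and let
  $D=(k+\mu+2,l+\mu+2)$. Choose a minimal subscheme $Z'\subseteq Z_0$
  with $H^1(\II_{Z'}(K_S+D))\neq0$. It has some length $z'>0$. Serre
  duality provides a nonsplit extension
  $$0\longrightarrow\OO\longrightarrow\EE\longrightarrow
  \II_{Z'}(D)\longrightarrow0 .$$
  The double dual of $\EE$ is an extension of $\II_{Z''}(D)$ by $\OO$
  for some $Z''\subseteq Z'$. That extension pulls back to ours, so it
  is nonsplit, and minimality gives $Z''=Z'$. Hence $\EE$ is locally
  free, with $c_1=D$ and $c_2=z'$.

  Since $D^2>2w^2\geq4z'$, we obtain a sequence (\ref{bog}). Both
  coordinates of $2N-D$ are positive. In particular there is no nonzero
  map $\OO(N)\longrightarrow\OO$, so the composite
  $\OO(N)\longrightarrow\II_{Z'}(D)$ is nonzero. It defines a nonzero
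  effective divisor $A$ of class $D-N$ containing $Z'$. Computing $c_2$
  from (\ref{bog}) gives $z'\geq N\cdot A\geq w|A|/2$. Thus
  $|A|\leq2z/w$, and
  $$z'\geq A\cdot D-A^2\geq A\cdot(k,l)+(\mu+2-z/w)|A|
  >A\cdot(k,l)+\lambda|A| .$$
  On the other hand, if $f$ is an equation for $A$ near $Z_0$, then
  $$z'\leq\dim R/fR=\dim\ker(f\mid R)\leq\dim\ker(f\mid H^0(\OO_Z))
  =\deg(Z\wedge\pi^*A).$$
  This contradicts the hypothesis and proves the claim.

  Choose affine coordinates $s_1,s_2$ on the two factors that are
  regular along $Z_0$. Let $R_{i,j}\subseteq R$ be the image of the
  polynomials of bidegree at most $(i,j)$. Multiplication by $s_1$ maps
  $R_{i,j}/R_{i-1,j}$ onto $R_{i+1,j}/R_{i,j}$. The dimensions of these
  quotients are therefore nonincreasing in $i$, and their sum is at
  most $z$. So $\rho(i+1,j)-\rho(i,j)\leq z/w$ for $i\geq w$, and
  likewise in the second variable. It follows that $\rho(k,l)\geq
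  z_0-2\mu z/w$, which gives the lemma.
\end{proof}

\section{Curves in the Jacobian}

We regard $J$ as the group of line bundles of degree zero on $C$. For
$j\geq1$, let $\Delta_j\subseteq J$ be the closed subset of bundles
$\OO_C(X-Y)$ with $X$ and $Y$ effective of degree $j$. These subsets
increase with $j$. In this section we give two lower bounds for the
ratio $\Theta\cdot\Gamma/\mult_0\Gamma$, where $\Gamma\subset J$ is an
irreducible curve through the origin.

\begin{defi}
  The \emph{norm} of $\eta\in J$ is
  $$\|\eta\|=\max_L\,|h^0(L\otimes\eta)-h^0(L)|,$$
  where $L$ runs over all line bundles on $C$.
\end{defi}

\begin{lemm}\label{normbound}
  For every $\eta\in\Gamma$ we have
  $\Theta\cdot\Gamma\geq\|\eta\|\,\mult_0\Gamma$.
\end{lemm}
\begin{proof}
  Let $L$ be a line bundle. Subtracting $h^0(L\otimes\eta)$ general
  points from $L$ removes all sections of $L\otimes\eta$. We then add
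  general points until the degree is $g-1$. The result is a bundle $L'$
  of degree $g-1$ with
  $$h^0(L'\otimes\eta)=0\qquad\mbox{and}\qquad
  h^0(L')\geq h^0(L)-h^0(L\otimes\eta).$$
  The divisor $\{\xi\in J: h^0(L'\otimes\xi)>0\}$ is a translate of
  $\Theta$. It misses $\eta$, so it does not contain $\Gamma$. Its
  multiplicity at the origin is $h^0(L')$, by Riemann's singularity
  theorem (Chapter VI of \cite{acgh}). Therefore
  $$\Theta\cdot\Gamma\geq(h^0(L)-h^0(L\otimes\eta))\,\mult_0\Gamma .$$
  For the opposite sign, apply this to the curve $-\Gamma$, its point
  $\eta^{-1}$, and the bundle $L\otimes\eta$.
\end{proof}

The second bound uses the two pencils on $C$ to control intersections
with the diagonal of $C\times C$. Pencils of degree about $\sqrt g$
play a similar role in Kouvidakis's work on the nef cone of the
symmetric square \cite{kouvidakis}.

\begin{lemm}\label{differencebound}
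  If $\Gamma\subseteq\Delta_j$ with $j\leq1+(g-1)/b$, then
  $$\Theta\cdot\Gamma\geq\Big(1+\frac{g-1}{b}\Big)\mult_0\Gamma .$$
\end{lemm}
\begin{proof}
  Let $T$ be a smooth projective curve. We identify a map
  $x:T\longrightarrow C$ with its graph in $C\times T$, and we give
  constant maps degree zero. Then $x\cdot x=-(2g-2)\deg x$. For any two
  maps $x$ and $y$,
  \begin{equation}\label{pair}
    x\cdot y\leq b\,(\deg x+\deg y).
  \end{equation}
  This is clear if $x=y$ or if both are constant. Otherwise, since
  $\pi$ is birational onto its image, one of the two projections
  $f:C\longrightarrow\PP^1$ satisfies $fx\neq fy$. Then $x\cdot y$ is at
  most the number $\deg fx+\deg fy$ of coincidences of $fx$ and $fy$,
  and $\deg f\leq b$.

  Next, no divisor of degree at most $j$ on $C$ moves. Indeed, suppose
  that $\psi:C\longrightarrow\PP^1$ has degree $e$. The curve
  $\psi(p)=\psi(q)$ in $C\times C$ is the sum of the diagonal and a
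  residual curve. The latter has degree $e-1$ over each factor and
  meets the diagonal $2g-2+2e$ times. Applying (\ref{pair}) to the
  normalizations of its components gives $2g-2+2e\leq2b(e-1)$, so $e>j$.
  Consequently the Abel map $\Sym^iC\longrightarrow\Pic^iC$ is a closed
  immersion for $i\leq j$.

  Choose an irreducible curve in $C^j\times C^j$ that dominates
  $\Gamma$, and let $T$ be its normalization. The map $T\longrightarrow
  J$ is given by a divisor $X-Y$ on $C\times T$, where $X=\sum x_i$ and
  $Y=\sum y_i$ are sums of $j$ graphs. After cancelling common terms
  and decreasing $j$, we may assume that $X$ and $Y$ have no common
  component. Still $j\geq1$. Let $\delta$ be the degree of the pullback
  of $\Theta$ to $T$. Let $T_0\subset T$ be the scheme-theoretic fiber
  over the origin and let $m$ be its length. Then
  $\delta/m=\Theta\cdot\Gamma/\mult_0\Gamma$.

  The pullback of $\Theta$ is the inverse of the determinant of
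  cohomology of $\OO(X-Y)$ twisted by a bundle of degree $g-1$ on $C$.
  So Grothendieck--Riemann--Roch gives $\delta=-(X-Y)^2/2$. Put
  $h=\sum\deg x_i+\sum\deg y_i$. Expanding the square and using
  (\ref{pair}), we find
  $$\delta\geq\big(g-1-b(j-1)\big)h+X\cdot Y
  \qquad\mbox{and}\qquad X\cdot Y\leq bjh .$$
  Because the Abel map is a closed immersion, $X$ and $Y$ coincide over
  $T_0$. Hence $X\cdot Y\geq jm$, and so $h\geq m/b$. The coefficient
  $g-1-b(j-1)$ is nonnegative, and we conclude that
  $$\delta\geq\big(g-1-b(j-1)\big)\frac mb+jm
  =\Big(1+\frac{g-1}{b}\Big)m .$$
\end{proof}

\section{Line bundles of small norm}

Every element of $\Delta_j$ has norm at most $j$. In order to combine
Lemmas \ref{normbound} and \ref{differencebound} we need an approximate
converse. We first look for an expression of $\eta$ as a difference up
to a twist by some $\OO_C(c,d)$, and then remove the twist.

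\begin{defi}
  A \emph{presentation} of $\eta\in J$ is a triple $\tau=(c,d,E)$, where
  $c$ and $d$ are integers, $E$ is a divisor on $C$, and
  $\eta\cong\OO_C(c,d)(E)$. We call $(c,d)$ its \emph{twist}.
\end{defi}

Given $\tau$, write $E=X-Y$ with $X$ and $Y$ effective and disjoint, of
degrees $x$ and $y$. Since $\eta$ has degree zero, $y-x=cb+da$. We
attach to $\tau$ its \emph{size}
$$t(\tau)=1+|c|+|d|+(x+y)/a$$
and the affine function of two real variables
\begin{equation}\label{phi}
  \phi_\tau(u,v)=cv+du-y=-x-c(b-v)-d(a-u).
\end{equation}
Its value at $o=(a/2,b/2)$ is $-(x+y)/2$.

A divisor $A$ on $S$ of class $(\alpha,\beta)$ yields a new presentation
$$\tau+A=(c+\alpha,\ d+\beta,\ E-\pi^*A).$$
When $A$ is effective, the two expressions in (\ref{phi}) give
\begin{equation}\label{moves}
\begin{aligned}
  \phi_{\tau-A}(u,v)&=\phi_\tau(u,v)+\deg(Y\wedge\pi^*A)-\alpha v-\beta u,\\
  \phi_{\tau+A}(u,v)&=\phi_\tau(u,v)+\deg(X\wedge\pi^*A)
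  -\alpha(b-v)-\beta(a-u).
\end{aligned}
\end{equation}

\begin{lemm}\label{twosided}
  Let $u$ and $v$ be integers such that $u$ and $u+c$ lie in $[1,a-1]$
  and $v$ and $v+d$ lie in $[1,b-1]$. Put $k=u+c-1$ and $l=v+d-1$. Then
  \begin{itemize}
  \item[(a)] $\phi_\tau(u,v)+cd\leq\|\eta\|+\nu$, and
  \item[(b)] $\phi_\tau(u,v)+cd\geq-\|\eta\|-2\nu-\df(Y;k,l)
    -\df(X;a-2-k,b-2-l)$.
  \end{itemize}
\end{lemm}
\begin{proof}
  Let $L=\OO_C(u-1,v-1)$ and $M=\OO_C(k,l)$. Then $L\otimes\eta\cong
  M(X-Y)$ and
  $$(k+1)(l+1)-y=uv+\phi_\tau(u,v)+cd .$$
  By (\ref{sections}), $h^0(M(X-Y))\geq(k+1)(l+1)-y$ and $h^0(L)\leq
  uv+\nu$. This proves (a).

  Since $X$ and $Y$ are disjoint, the intersection of $H^0(M(X-Y))$ and
  $H^0(M)$ inside $H^0(M(X))$ is $H^0(M(-Y))$. Therefore
  $$h^0(M(X-Y))\leq h^0(M(-Y))+\big(h^0(M(X))-h^0(M)\big).$$
  By (\ref{sections}), the first term is at most
  $(k+1)(l+1)+\nu-y+\df(Y;k,l)$. By Riemann--Roch, the second is $x$
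  minus the number of conditions that $X$ imposes on $H^0(K_C\otimes
  M^{-1})$. This space contains the elements of $V(a-2-k,b-2-l)$ that
  vanish at the nodes, and these have codimension at most $\nu$. If
  such an element vanishes on $X$ as a section of $K_C\otimes M^{-1}$,
  then it does so as a section of $\OO_C(a-2-k,b-2-l)$. So the second
  term is at most $\df(X;a-2-k,b-2-l)+\nu$. Since $h^0(L)\geq uv$, part
  (b) follows.
\end{proof}

For $0<w\leq a/2$, let $R_w$ be the rectangle $[w,a-w]\times[w,b-w]$.

\begin{lemm}\label{localmax}
  Let $\tau$ be a presentation of $\eta$, let $p\in R_w$, and put
  $r=t(\tau)a/w$. Suppose that $r\leq w/100$ and that $\phi_{\tau\pm
    A}(p)\leq\phi_\tau(p)$ for every effective $A$ with $|A|\leq4r$.
  Then
  $$\phi_\tau(p)\geq-\|\eta\|-O(\nu+r^2).$$
\end{lemm}
\begin{proof}
  Write $p=(u,v)$ and $t=t(\tau)$, so that $1\leq t\leq r$. We apply
  Lemma \ref{twosided}(b) at $(\lfloor u\rfloor,\lfloor v\rfloor)$,
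  where $\phi_\tau$ differs from $\phi_\tau(p)$ by at most $t$. As
  $|cd|\leq r^2$, it suffices to show that both defects are
  $O(\nu+r^2)$.

  Each of $k$, $l$, $a-2-k$ and $b-2-l$ is at least $w-t-1\geq w/2$.
  Also $x,y\leq ta=rw\leq(w/2)^2/2$. For $A$ effective of class
  $(\alpha,\beta)$ with $|A|\leq4r$, the hypothesis and (\ref{moves})
  give
  \begin{align*}
    \deg(Y\wedge\pi^*A)&\leq\alpha v+\beta u\leq A\cdot(k,l)+(t+1)|A|,\\
    \deg(X\wedge\pi^*A)&\leq\alpha(b-v)+\beta(a-u)
    \leq A\cdot(a-2-k,b-2-l)+(t+1)|A|.
  \end{align*}
  Now Lemma \ref{defect}, with $w/2$ in place of $w$ and $\lambda=t+1$,
  bounds each defect by $\nu+4r(t+2+2r)$.
\end{proof}

\begin{lemm}\label{boundedsize}
  If $\|\eta\|\leq a$, then $\eta$ has a presentation of size $O(1)$.
\end{lemm}
\begin{proof}
  Let $n=\lceil\sqrt a\rceil$. Then $h^0(\OO_C(n,n))>a$, so
  $\eta\otimes\OO_C(n,n)$ has a nonzero section. Its divisor gives a
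  presentation with twist $(-n,-n)$, with $y=0$, and with $x=n(a+b)$.
  Among all presentations with $|c|,|d|\leq a/20$, choose $\tau$ with
  $x+y$ minimal. Then $x+y=O(a^{3/2})$.

  Choose integers $u$ and $v$ such that $u-a/2$ and $v-b/2$ have
  absolute value between $a/4$ and $a/4+1$, and such that
  $d(u-a/2)\geq0$ and $c(v-b/2)\geq0$. Then
  $$\phi_\tau(u,v)\geq(|c|+|d|)\,a/4-(x+y)/2,$$
  whereas $|cd|\leq(|c|+|d|)\,a/40$. Lemma \ref{twosided}(a) now gives
  \begin{equation}\label{twistbound}
    t(\tau)=O\big(1+(x+y)/a\big).
  \end{equation}
  In particular $t(\tau)=O(\sqrt a)$.

  We apply Lemma \ref{localmax} with $w=a/2$ and $p=o$, so that
  $r=2t(\tau)=O(\sqrt a)$. For $|A|\leq4r$ the twists of $\tau\pm A$
  still have coordinates of absolute value at most $a/20$. The
  hypothesis of that lemma therefore holds by the minimality of $x+y$.
  We obtain $(x+y)/2\leq\|\eta\|+O(\nu+r^2)=O(a)$, and
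  (\ref{twistbound}) completes the proof.
\end{proof}

We remove the twist by a convexity argument.

\begin{prop}\label{converse}
  There is an absolute constant $\kappa>0$ with the following property.
  If $\|\eta\|\leq a-\kappa a^{4/5}$, then $\eta\cong\OO_C(X-Y)$ for
  effective divisors $X$ and $Y$ of degree at most $\|\eta\|+\kappa
  a^{4/5}$.
\end{prop}
\begin{proof}
  Assume only that $\|\eta\|\leq a$, and put $w=a^{4/5}$. We will show
  that either $\|\eta\|\geq a-O(w)$, or $\eta$ has a presentation with
  twist $(0,0)$ and $y\leq\|\eta\|+O(w)$. This suffices, since $x=y$
  when the twist is $(0,0)$.

  Fix a presentation $\tau_0=(c_0,d_0,E_0)$ of size $O(1)$, as in Lemma
  \ref{boundedsize}. Abbreviate $\phi_{\tau_0+A}$ to $\phi_A$, and call
  the twist of $\tau_0+A$ the twist of $A$. For $p\in R_w$ define
  $$F(p)=\max_{|A|\leq w}\phi_A(p).$$
  The coefficients of these $\phi_A$ are integers in a bounded range, so
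  $F$ is the maximum of finitely many affine functions. We have
  $F\geq\phi_0\geq-O(a)$.

  \smallskip\noindent\emph{Step 1: a lower bound for $F$.}
  Let $|A|\leq w$. By (\ref{overlap}), the negative part of
  $E_0-\pi^*A$ has degree at least
  $$\deg\pi^*A^+-\deg(\pi^*A^+\wedge\pi^*A^-)-O(a)
  \geq\deg\pi^*A^+-w|A|/2-O(a).$$
  Let $(\alpha^\pm,\beta^\pm)$ be the class of $A^\pm$. For $(u,v)\in
  R_w$ it follows that
  \begin{align*}
    \phi_A(u,v)&\leq-\alpha^+(b-v)-\beta^+(a-u)-\alpha^-v-\beta^-u
    +w|A|/2+O(a)\\
    &\leq-w|A|/2+O(a).
  \end{align*}
  So any $A$ at which the maximum $F(p)$ is attained has $|A|=O(a/w)$,
  and $\tau_0+A$ has size $O(a/w)$. For this presentation the number $r$
  of Lemma \ref{localmax} is $O(a^2/w^2)=O(a^{2/5})$. Thus $r\leq w/100$,
  $|A|+4r\leq w$ and $r^2=O(w)$. The lemma applies and gives
  \begin{equation}\label{lowerF}
    F(p)\geq-\|\eta\|-O(w)\qquad\mbox{for all }p\in R_w .
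  \end{equation}

  From now on $p=(u,v)$ is a point at which $F$ attains its minimum on
  $R_w$. Call $A$ \emph{nearly maximal} if $|A|=O(a/w)$ and
  $\phi_A(p)\geq F(p)-O(w)$. The implied constants here will be enlarged
  only a bounded number of times.

  \smallskip\noindent\emph{Step 2: the origin lies in the convex hull of
    the twists of the nearly maximal divisors.}
  A divisor $A$ of twist $(c,d)$ has $\partial\phi_A/\partial u=d$ and
  $\partial\phi_A/\partial v=c$. Since $p$ minimizes $F$, some convex
  combination $(\bar c,\bar d)$ of the twists of divisors attaining
  $F(p)$ satisfies
  $$\bar d\,(u'-u)+\bar c\,(v'-v)\geq0\qquad\mbox{for all }(u',v')\in R_w .$$
  Hence $\bar d>0$ forces $u=w$, and $\bar d<0$ forces $u=a-w$.
  Similarly $\bar c>0$ forces $v=w$, and $\bar c<0$ forces $v=b-w$. Every
  $\phi_A$ is nonpositive at $o$, so
  $$F(p)+|\bar d|\,(a/2-w)+|\bar c|\,(b/2-w)\leq0 .$$
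  Therefore $\bar c$ and $\bar d$ are $O(1)$.

  If $\bar d>0$, subtract $\lceil\bar d\rceil$ rulings of class $(0,1)$
  from each divisor in the combination. If $\bar d<0$, add
  $\lceil-\bar d\rceil$ such rulings. By (\ref{moves}) and the position
  of $u$, the value at $p$ drops by at most $O(w)$. There is an
  analogous operation for $\bar c$, with rulings of class $(1,0)$.
  Applying neither, one, or both operations produces nearly maximal
  divisors. The convex hull of their twists contains a possibly
  degenerate rectangle that contains $(0,0)$.

  By Carath\'eodory's theorem there are at most three nearly maximal
  divisors $A_i$, of twists $(c_i,d_i)$, and real numbers $\lambda_i>0$
  such that
  \begin{equation}\label{hull}
    \sum_i\lambda_i\,(c_i,d_i)=(0,0).
  \end{equation}

  \smallskip\noindent\emph{Step 3: operations on nearly maximal
    divisors.}
  Write $n_+=\max(n,0)$. For integers $n$ and $i,j\geq0$ one has
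  $$0\leq n_++(n+i+j)_+-(n+i)_+-(n+j)_+\leq\min(i,j).$$
  Summing this over the points of $C$ shows that, for effective $P$ and
  $Q$,
  \begin{equation}\label{modular}
    0\leq\phi_{A+P}+\phi_{A+Q}-\phi_A-\phi_{A+P+Q}
    \leq\deg(\pi^*P\wedge\pi^*Q).
  \end{equation}

  Let $A$ and $B$ be nearly maximal. Every $A'$ between $A\wedge B$ and
  $A\vee B$ has $|A'|\leq|A|+|B|=O(a/w)$, and so $\phi_{A'}(p)\leq F(p)$.
  The effective divisors $A-A\wedge B$ and $B-A\wedge B$ have no common
  component. The upper bound in (\ref{modular}) and (\ref{overlap})
  therefore give
  $$\phi_{A\wedge B}(p)+\phi_{A\vee B}(p)
  \geq\phi_A(p)+\phi_B(p)-O(a^2/w^2)\geq2F(p)-O(w).$$
  Hence $A\wedge B$ and $A\vee B$ are nearly maximal. If moreover $A\leq
  A'\leq B$, the lower bound in (\ref{modular}) gives
  $$\phi_{A'}(p)+\phi_{A+B-A'}(p)\geq\phi_A(p)+\phi_B(p)\geq2F(p)-O(w),$$
  so $A'$ is nearly maximal too.

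  \smallskip\noindent\emph{Step 4: conclusion.}
  Let $A_{\min}$ and $A_{\max}$ be the coefficientwise minimum and
  maximum of the $A_i$, with twists $(c_-,d_-)$ and $(c_+,d_+)$. Both are
  nearly maximal by Step 3. We have $c_-\leq c_i\leq c_+$ and $d_-\leq
  d_i\leq d_+$ for all $i$. So (\ref{hull}) gives $c_-,d_-\leq0\leq
  c_+,d_+$.

  Suppose first that none of these four integers is zero. Then
  (\ref{phi}) gives
  $$\phi_{A_{\min}}(p)\leq-u-v\qquad\mbox{and}\qquad
  \phi_{A_{\max}}(p)\leq-(a-u)-(b-v).$$
  Adding, we get $2F(p)\leq-a-b+O(w)$. By (\ref{lowerF}), $\|\eta\|\geq
  a-O(w)$.

  Suppose next that $c_-=0$. Then (\ref{hull}) forces every $c_i$ to
  vanish, and some $d_i$ is nonnegative. For this $i$, the divisor
  $A_i-A_{\min}$ is effective of class $(0,d_i-d_-)$, so it is a sum of
  $d_i-d_-$ rulings. Adding $-d_-$ of them to $A_{\min}$ gives a divisor
  $A'$ of twist $(0,0)$ with $A_{\min}\leq A'\leq A_i$. If instead
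  $c_+=0$, we choose $i$ with $d_i\leq0$ and find $A'$ of twist $(0,0)$
  between $A_i$ and $A_{\max}$ in the same way. The cases $d_-=0$ and
  $d_+=0$ are symmetric. In each case $A'$ is nearly maximal by Step 3.
  By (\ref{lowerF}), the presentation $\tau_0+A'$ has
  $$y=-\phi_{A'}(p)\leq-F(p)+O(w)\leq\|\eta\|+O(w).$$
\end{proof}

\section{The Seshadri constant}

We can now prove the theorem announced in the introduction.

\begin{theo}\label{main}
  There is an absolute constant $\gamma$ such that
  $$\sqrt g-\gamma\,g^{2/5}\leq\eps(J)\leq\sqrt g$$
  whenever $J$ is the Jacobian of a balanced curve of genus $g\geq2$, or
  of a very general curve of genus $g\geq2$.
\end{theo}
\begin{proof}
  The upper bound is Theorem \ref{upper}. For the lower bound we may
  assume that $g$ is large, at the cost of increasing $\gamma$.

  Let $C$ be balanced of width $a$, and let $\kappa$ be as in
  Proposition \ref{converse}. Suppose that an irreducible curve
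  $\Gamma\subset J$ through the origin satisfies
  $$\frac{\Theta\cdot\Gamma}{\mult_0\Gamma}\leq a-2-\kappa a^{4/5}.$$
  By Lemma \ref{normbound}, every $\eta\in\Gamma$ has norm at most
  $a-2-\kappa a^{4/5}$. By Proposition \ref{converse},
  $\Gamma\subseteq\Delta_{a-2}$. But
  $$1+\frac{g-1}{b}=a-\frac{a+\nu}{b}\geq a-2,$$
  so Lemma \ref{differencebound} applies and shows that the ratio is at
  least $a-2$. This is a contradiction. Hence
  $$\eps(J)\geq a-2-\kappa a^{4/5}=\sqrt g-O(g^{2/5}).$$

  To pass to a very general curve, take a balanced curve $C'$ of genus
  $g$ from Lemma \ref{existence}, with Jacobian $J'$. For a rational
  number $s>0$, the inequality $\eps(J)>s$ says that $\sigma^*\Theta-sE$
  is ample, where $\sigma$ is the blow-up of $J$ at the origin and $E$ is
  the exceptional divisor (see Section 5.1 of \cite{pag}). Ampleness is
  an open condition in families and the moduli space of curves is
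  irreducible. So for each positive rational $s<\eps(J')$, the
  inequality $\eps(J)>s$ holds on a dense open subset of moduli. On the
  intersection of these countably many subsets we have
  $\eps(J)\geq\eps(J')$.
\end{proof}

\begin{rema}
  Theorem \ref{main} is an asymptotic statement. Our argument does not
  decide whether $\eps(J)$ is exactly $\sqrt g$ for a very general curve
  of large genus. Apart from a bounded amount and the difference between
  $a$ and $\sqrt g$, the whole error comes from Proposition
  \ref{converse}.
\end{rema}

\begin{exem}
  No genericity is asked of a balanced curve, so the theorem applies to
  explicit curves over $\Q$. Let $C$ be the closure in $S$ of
  $$x^ay^a+x^a+y^a=1 .$$
  It is the preimage of the curve $XY+X+Y=1$ under the map that raises
  both coordinates to the $a$th power. The latter curve is smooth of
  class $(1,1)$. It meets the four branch rulings transversally and
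  avoids their intersection points. So $C$ is smooth of class $(a,a)$
  and genus $(a-1)^2$, and its Jacobian satisfies
  $$a-O(a^{4/5})\leq\eps(J)\leq a-1 .$$
  By the theorem of Buser and Sarnak, the same Jacobian has a nonzero
  period of squared length $O(\log a)$.
\end{exem}

\begin{thebibliography}{99}

\bibitem{acgh}
{\scshape E.~Arbarello, M.~Cornalba, P.~A. Griffiths \& J.~Harris} --
\emph{Geometry of algebraic curves. Vol.~I}, Grundlehren Math. Wiss.,
vol.~267, Springer, New York, 1985.

\bibitem{bauerszemberg}
{\scshape T.~Bauer \& T.~Szemberg} -- ``Local positivity of principally
polarized abelian threefolds'', \emph{J. Reine Angew. Math.}
\textbf{531} (2001), p.~191--200.

\bibitem{beltramettisommese}
{\scshape M.~Beltrametti \& A.~J. Sommese} -- ``Zero cycles and $k$th
order embeddings of smooth projective surfaces'', in \emph{Problems in
the theory of surfaces and their classification (Cortona, 1988)},
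Sympos. Math., vol.~32, Academic Press, London, 1991, p.~33--48.

\bibitem{bogomolov}
{\scshape F.~A. Bogomolov} -- ``Holomorphic tensors and vector bundles on
projective varieties'', \emph{Math. USSR Izv.} \textbf{13} (1979),
p.~499--555.

\bibitem{busersarnak}
{\scshape P.~Buser \& P.~Sarnak} -- ``On the period matrix of a Riemann
surface of large genus'', \emph{Invent. Math.} \textbf{117} (1994),
p.~27--56.

\bibitem{debarre}
{\scshape O.~Debarre} -- ``Seshadri constants of abelian varieties'', in
\emph{The Fano Conference}, Univ. Torino, Turin, 2004, p.~379--394.

\bibitem{huybrechtslehn}
{\scshape D.~Huybrechts \& M.~Lehn} -- \emph{The geometry of moduli spaces
of sheaves}, second ed., Cambridge Univ. Press, Cambridge, 2010.

\bibitem{kouvidakis}
{\scshape A.~Kouvidakis} -- ``Divisors on symmetric products of curves'',
\emph{Trans. Amer. Math. Soc.} \textbf{337} (1993), p.~117--128.

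\bibitem{lazperiods}
{\scshape R.~Lazarsfeld} -- ``Lengths of periods and Seshadri constants of
abelian varieties'', \emph{Math. Res. Lett.} \textbf{3} (1996),
p.~439--447.

\bibitem{pag}
\bysame, \emph{Positivity in algebraic geometry. I}, Ergeb. Math.
Grenzgeb. (3), vol.~48, Springer, Berlin, 2004.

\bibitem{reider}
{\scshape I.~Reider} -- ``Vector bundles of rank 2 and linear systems on
algebraic surfaces'', \emph{Ann. of Math. (2)} \textbf{127} (1988),
p.~309--316.

\bibitem{steffens}
{\scshape A.~Steffens} -- ``Remarks on Seshadri constants'',
\emph{Math. Z.} \textbf{227} (1998), p.~505--510.

\end{thebibliography}

\end{document}
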